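\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\renewcommand{\theequation}{\thesection.\alph{equation}}
\@addtoreset{equation}{section}
\makeatother
\def\Tr{\operatorname{Tr}}
\def\vol{\operatorname{vol}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}

\begin{document}
\title[Isospectral convex domains]{Compactness of Neumann isospectral\\ convex domains in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that the smooth convex domains in $\R^4$ with a given Neumann spectrum form a compact set in the $C^\infty$ topology, modulo translations. Without convexity, an integral bound on the negative principal curvatures gives bounds on all derivatives of the second fundamental form. In every dimension, and for Dirichlet as well as Neumann conditions, we obtain compactness for convex domains whose isoperimetric ratio is close to that of the ball.
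\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
The spectrum of the Laplacian does not determine a Euclidean domain. In dimension four and above it does not even determine a convex one \cite{GW}. It is therefore natural to ask whether the smooth domains with a given spectrum at least form a compact set. For the Dirichlet problem in the plane, Melrose \cite{M} bounded all derivatives of the boundary curvature by heat invariants, and Osgood, Phillips and Sarnak \cite{OPS2} proved compactness. For closed surfaces see \cite{OPS1}. For closed three-manifolds see \cite{A,BPP} and the recent work of Li, Wu and Zhou \cite{LWZ}.

The problem becomes harder as the dimension grows because of scaling. If $L$ is the second fundamental form of a hypersurface in $\R^m$, the scale invariant quantity is $\int|L|^{m-1}$. The planar argument starts from a bound on $\int|L|^2$. This bound is subcritical for $m=2$, critical for $m=3$, and supercritical for $m\ge4$. In $\R^4$ it does not prevent convex domains from developing a conical point. We know of no earlier smooth compactness theorem for isospectral domains in the supercritical range. Here we settle the problem for convex domains in $\R^4$ with the Neumann condition.

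\subsection{The heat trace}
A {\it domain} $M\subset\R^m$ will be the closure of a bounded connected open set with smooth boundary. The sign of $L$ is chosen so that $L$ is the identity on the boundary of the unit ball. Thus $L\ge0$ if $M$ is convex; strict convexity is never assumed. We write $L=L^+-L^-$ for the decomposition into positive and negative parts, and $\nabla$ for the Levi-Civita connection of $\partial M$. Repeated indices are summed over an orthonormal frame of $\partial M$. A {\it monomial} of {\it degree} $r$ and {\it weight} $w$ is a complete contraction of
\begin{equation}\label{e-mon}
\nabla^{j_1}L\otimes\dots\otimes\nabla^{j_r}L\quad\text{where}\quad(j_1+1)+\dots+(j_r+1)=w\,.
\end{equation}
Let $\Delta^+$ and $\Delta^-$ be the non-negative Neumann and Dirichlet Laplacians. We shall use the following known facts; see \cite{S} for the expansion and \cite{BG,G2} for the coefficients.

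\begin{theorem}\label{t-known}
Let $M$ be a compact Riemannian manifold of dimension $m$ with smooth boundary.
\begin{enumerate}
\item As $t\downarrow0$, $\Tr(e^{-t\Delta^\pm})\sim\sum_{n\ge0}t^{(n-m)/2}a_n^\pm(M)$. The coefficients $a_0^\pm$ and $a_1^\pm$ are non-zero universal multiples of $\vol(M)$ and $\vol(\partial M)$.
\item If $n$ is odd and $M$ is flat near $\partial M$, then $a_n^\pm(M)$ is the integral over $\partial M$ of a universal linear combination of monomials of weight $n-1$.
\item If $M$ is a domain in $\R^m$, then $a_4^+(M)=\frac1{360}(4\pi)^{-m/2}\int_{\partial M}\mathcal C(L)$, where
$$\textstyle\mathcal C(L):=\frac{40}3L_{aa}L_{bb}L_{cc}+8L_{ab}L_{ab}L_{cc}+\frac{32}3L_{ab}L_{bc}L_{ac}\,.$$
\end{enumerate}
\end{theorem}

\subsection{Compactness in dimension four}
A family of convex domains is {\it compact} if every sequence in it has a subsequence which, after translations, converges to a member of the family. Convergence means that the boundaries are radial graphs of positive functions which converge in $C^\infty(S^{m-1})$. Our main result is:

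\begin{theorem}\label{t-main}
The convex domains in $\R^4$ with a given Neumann spectrum form a compact family.
\end{theorem}

The curvature estimate behind Theorem \ref{t-main} needs much less than convexity.

\begin{theorem}\label{t-neg}
Let $\mathcal F$ be a family of domains in $\R^4$ with the same Neumann spectrum. Suppose that $\int_{\partial M}|L^-|^p$ is bounded on $\mathcal F$ for some $p>3$. Then $\sup_{\partial M}|\nabla^kL|$ is bounded on $\mathcal F$ for every $k\ge0$.
\end{theorem}

The hypothesis holds, for example, if the principal curvatures are uniformly bounded below.

\subsection{Other dimensions}
The isoperimetric ratio
$$\mathcal I(M):=\vol(\partial M)^m\vol(M)^{1-m}$$
is a spectral invariant. Let $B^m$ be the unit ball.

\begin{theorem}\label{t-ball}
For each $m\ge3$ there is $\delta_m>0$ with the following property. Let $M\subset\R^m$ be a convex domain with $\mathcal I(M)\le\mathcal I(B^m)+\delta_m$. Then the convex domains with the same Dirichlet spectrum as $M$ form a compact family. So do those with the same Neumann spectrum.
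\end{theorem}

\begin{remark}\rm
We do not settle the compactness problem for all convex domains when $m\ge5$, nor for the Dirichlet condition when $m=4$. The Dirichlet counterpart of $\mathcal C$ has the coefficients $\frac{40}{21}$, $-\frac{88}7$, $\frac{320}{21}$. It has opposite signs at the principal curvatures $(1,0,0)$ and $(1,1,0)$, so it gives no estimate.
\end{remark}

\subsection{Method of proof}
All three coefficients of $\mathcal C$ are positive. Hence, on a convex domain in $\R^4$, the invariant $a_4^+$ bounds the scale invariant integral $\int|L|^3$. Donnelly \cite{D} made a similar use of a sign condition to control a cubic heat invariant of a Schr\"odinger operator. We pass from this critical bound to pointwise bounds by a blow-up argument which rests on two lemmas. The first is the analogue, for our boundary problems, of the leading term formulas in \cite{G1,M,OPS1}. Set
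$$\beta_j:=\int_0^1\{s(1-s)\}^{j-1/2}ds\,.$$

\begin{lemma}\label{l-lead}
Let $k\ge1$ and let $M$ be a domain in $\R^m$. Then
$$a_{2k+3}^\pm(M)=(4\pi)^{1-m/2}c_k^\pm\int_{\partial M}|\nabla^kL|^2+\int_{\partial M}\mathcal P_k^\pm,$$
where $\mathcal P_k^\pm$ is a universal linear combination of monomials (\ref{e-mon}) of weight $2k+2$ with $r\ge3$ and all $j_i\le k$, and where
$$c_k^-=\frac{(-1)^k\beta_{k+1}}{16\pi^{3/2}(k+2)!}\quad\text{and}\quad c_k^+=(4k^2+10k+5)c_k^-\,.$$
\end{lemma}

The second excludes the limits of the blow-up.

\begin{lemma}\label{l-liou}
Let $m\ge3$. Let $\Sigma$ be a complete, connected, co-oriented smooth immersed hypersurface in $\R^m$ with $L\ge0$ and $0<\int_\Sigma|L|^{m-1}<\infty$. Then $\Sigma$ is compact.
\end{lemma}

In Section \ref{s-two} we compute a second variation of the heat invariants on a cylinder. In Section \ref{s-lead} we deduce Lemma \ref{l-lead} and turn it into an integral estimate. Lemma \ref{l-liou} is proved in Section \ref{s-liou}, and the three theorems in Section \ref{s-proof}.

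\section{A computation in dimension two}\label{s-two}

Let $\chi\in C^\infty[0,2]$ equal $1$ near $0$ and vanish near $2$. Put $\phi:=\chi(y)e^{-y}\cos x$. Let $X_\varepsilon$ be the cylinder $(\R/2\pi\Z)\times[0,2]$ with the metric $e^{2\varepsilon\phi}(dx^2+dy^2)$. As $\phi$ is harmonic near the boundary, $X_\varepsilon$ is flat there. The circle $y=2$ is a geodesic, and the circle $y=0$ has curvature $\varepsilon\cos x+O(\varepsilon^2)$. Consequently
\begin{equation}\label{e-test}
\int_{\partial X_\varepsilon}|\nabla^kL|^2=\pi\varepsilon^2+O(\varepsilon^3)\,.
\end{equation}

\begin{lemma}\label{l-cyl}
Let $b_j^\pm$ be the coefficient of $\varepsilon^2$ in $a_{2j+1}^\pm(X_\varepsilon)$. Then
$$b_j^-=\frac{(-1)^{j+1}\beta_j}{16\sqrt\pi\,(j+1)!}\quad\text{and}\quad b_j^+=(4j^2+2j-1)b_j^-\,.$$
\end{lemma}

\begin{proof}
Let $\sigma=1$ in the Neumann case and $\sigma=-1$ in the Dirichlet case. The Laplacian of $X_\varepsilon$ is $\Delta_\varepsilon=e^{-2\varepsilon\phi}\Delta_0$, and the boundary condition does not depend on $\varepsilon$. As $\lambda\to\infty$,
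\begin{equation}\label{e-res}
\Tr(\Delta_\varepsilon+\lambda)^{-2}\sim\sum_{n\ge0}\Gamma(1+\tfrac n2)a_n^\pm(X_\varepsilon)\lambda^{-1-n/2}\,.
\end{equation}
The parametrix of \cite{S} is uniform for small complex $\varepsilon$, so (\ref{e-res}) may be differentiated in $\varepsilon$. Let $G:=(\Delta_0+\lambda)^{-1}$. We expand
$$(\Delta_\varepsilon+\lambda)^{-1}=(\Delta_0+\lambda e^{2\varepsilon\phi})^{-1}e^{2\varepsilon\phi}$$
and find that the coefficient of $\varepsilon^2$ on the left of (\ref{e-res}) is
\begin{equation}\label{e-var}
-\Tr\partial_\lambda^2\{2\lambda\phi^2G-2\lambda^2(\phi G)^2\}\,.
\end{equation}
We need only the non-integer powers of $\lambda$ in its expansion.

By the method of images, we may replace $[0,2]$ by $[0,\infty)$ and $\chi$ by $1$. Indeed, up to exponentially small errors, this changes only terms which are supported away from $y=0$ and are computed with the Green's function of $\R^2$. That function is radial, so Taylor expansion shows that such terms give integer powers of $\lambda$.

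We now separate variables. For a frequency $\eta$, put
$$\Lambda:=(\eta^2+\lambda)^{1/2},\quad\Lambda_1:=((\eta+1)^2+\lambda)^{1/2},\quad S:=\Lambda+\Lambda_1,\quad P:=\Lambda\Lambda_1\,.$$
The Green's function on the half line is
$$G_\Lambda(y,z)=(2\Lambda)^{-1}\{e^{-\Lambda|y-z|}+\sigma e^{-\Lambda(y+z)}\}\,.$$
Thus (\ref{e-var}) becomes $-\sum_{\eta\in\Z}\partial_\lambda^2(\lambda J_1-\lambda^2J_2)$, where
\begin{align*}
J_1&:=\int_0^\infty e^{-2y}G_\Lambda(y,y)dy=\frac1{4\Lambda}+\frac\sigma{4\Lambda(1+\Lambda)},\\
J_2&:=\int_0^\infty\!\!\int_0^\infty e^{-y-z}G_\Lambda(y,z)G_{\Lambda_1}(y,z)\,dy\,dz\\
&\phantom{:}=\frac1{4P(1+S)}\left\{1+\frac1{1+S}+\frac\sigma{1+\Lambda}+\frac\sigma{1+\Lambda_1}\right\}.
\end{align*}
By Poisson summation, the sum differs from the integral over $\eta\in\R$ by an exponentially small amount.

Write $\Lambda_1=\Lambda(1+(2\eta+1)\Lambda^{-2})^{1/2}$ and expand the integrand in homogeneous terms $\eta^a\lambda^b\Lambda^c$. Only even $a$ contribute to the integral, and the resulting power of $\lambda$ is a non-integer exactly when $c$ is even. We therefore keep the part of the integrand which is even under $(\Lambda,\Lambda_1)\mapsto(-\Lambda,-\Lambda_1)$. Let $Q:=\lambda+\eta(\eta+1)$. Then
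\begin{gather*}
P^2-Q^2=\lambda,\qquad S^2-1=2(P+Q),\\
(1+S\Lambda)(P-Q)=(1-\eta)P+\eta(\Lambda^2-1)\,.
\end{gather*}
These identities and the symmetry $\eta\mapsto-\eta-1$ give
\begin{align*}
J_1^{\rm even}&=\frac\sigma{4(\Lambda^2-1)},\\
J_2^{\rm even}&=\frac{(P-Q)^2}{8\lambda^2P}+\frac\sigma{8\lambda}\left\{\frac{1-\eta}{\Lambda^2-1}+\frac{2+\eta}{\Lambda_1^2-1}-\frac1P\right\}.
\end{align*}
With $f(\eta):=(1+\eta)/(\Lambda^2-1)$, it follows that
$$(\lambda J_1-\lambda^2J_2)^{\rm even}=\frac{(1+\sigma)\lambda}{8P}-\frac{P-Q}4+\frac{\sigma\lambda}8\{f(\eta)-f(\eta+1)\}\,.$$
The last term integrates to zero, and $\partial_\lambda^2(P-Q)=-\frac14(2\eta+1)^2P^{-3}$. Hence
\begin{equation}\label{e-sum}
\sum_j\Gamma(j+\tfrac32)b_j^\pm\lambda^{-j-3/2}\sim-\frac1{16}\int_\R\frac{(2\eta+1)^2}{P^3}d\eta-\frac{1+\sigma}8\partial_\lambda^2\int_\R\frac{\lambda\,d\eta}P\,.
\end{equation}

To evaluate the integrals, put $u:=s(1-s)$ and
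$$D:=(1-s)\Lambda^2+s\Lambda_1^2=(\eta+s)^2+\lambda+u\,.$$
The beta integral gives $P^{-1}=\frac1\pi\int_0^1u^{-1/2}D^{-1}ds$ and $P^{-3}=\frac8\pi\int_0^1u^{1/2}D^{-3}ds$. Therefore
\begin{align*}
\int_\R\frac{d\eta}P&=\int_0^1u^{-1/2}(\lambda+u)^{-1/2}ds,\\
\int_\R\frac{(2\eta+1)^2}{P^3}d\eta&=\int_0^1u^{1/2}\{4(\lambda+u)^{-3/2}+3(1-4u)(\lambda+u)^{-5/2}\}ds\\
&=\int_0^1u^{-1/2}(1-4u)(\lambda+u)^{-3/2}ds\,.
\end{align*}
In the last step we integrated by parts, using $(du/ds)^2=1-4u$. We now expand in powers of $\lambda^{-1}$ and use $\beta_j-4\beta_{j+1}=\beta_j/(2j+2)$. The first term on the right of (\ref{e-sum}) gives the stated value of $b_j^-$. The second term vanishes for $\sigma=-1$, and adds $(j+1)(4j-2)b_j^-$ for $\sigma=1$.
\end{proof}

\begin{remark}\rm
For $j=1$ we recover the known planar coefficients $\frac1{256\sqrt\pi}$ and $\frac5{256\sqrt\pi}$ of $\int|L|^2$ in $a_3^-$ and $a_3^+$.
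\end{remark}

\section{The leading terms}\label{s-lead}

\begin{proof}[Proof of Lemma \ref{l-lead}]
We work with any compact manifold which is flat near its boundary and apply Theorem \ref{t-known} (2). There is no monomial of degree $1$ and weight $2k+2$, since $\nabla^{2k+1}L$ has an odd number of indices.

Consider a contraction of $\nabla^aL\otimes\nabla^bL$ with $a+b=2k$. By the Codazzi and Gauss equations, permuting the indices of either factor changes it by monomials of higher degree. Suppose that a factor which carries a derivative has two indices contracted with each other. We make one of them the outermost derivative and integrate by parts. This lowers the number of such internal contractions by one. When the process stops, neither $a$ nor $b$ is zero; otherwise the factor $\nabla^{2k}L$, which has at least four indices, would still have an internal contraction. So all contractions join the two factors, and $a=b=k$. Modulo monomials of higher degree, the integral is thus $\pm\int|\nabla^kL|^2$.

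A monomial of degree $r\ge3$ contains at most $2k-1$ derivatives. If one factor carries more than $k$ of them, we integrate by parts until it carries exactly $k$. The other factors then carry fewer than $k$.

This proves the formula with some universal constant in place of $c_k^\pm$. To find it, take $M=X_\varepsilon\times T$, where $T$ is a flat torus of dimension $m-2$ and volume $1$. Heat traces multiply, so $a_n^\pm(M)=(4\pi)^{1-m/2}a_n^\pm(X_\varepsilon)$. Since $\mathcal P_k^\pm=O(\varepsilon^3)$, Equation (\ref{e-test}) gives $\pi c_k^\pm=b_{k+1}^\pm$. Now apply Lemma \ref{l-cyl}.
\end{proof}

In the next estimate it is essential that no Sobolev constant of $\partial M$ appears.

\begin{lemma}\label{l-est}
For $k\ge1$ there is $C=C(m,k)$ such that, for every domain $M\subset\R^m$, either boundary condition, and $0\le j\le k$,
$$\int_{\partial M}|\nabla^jL|^{(2k+2)/(j+1)}\le C\left\{|a_{2k+3}^\pm(M)|+\int_{\partial M}|L|^{2k+2}\right\}.$$
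\end{lemma}

\begin{proof}
Hamilton's inequality \cite[\S12]{H} states that
$$\|\nabla T\|_{2s}^2\le C\|\nabla^2T\|_p\|T\|_q\quad\text{if}\quad\tfrac1p+\tfrac1q=\tfrac1s\le1,$$
where $T$ is a tensor on a closed manifold and $C$ depends only on $s$ and the dimension. Put $p_j:=(2k+2)/(j+1)$ and $f_j:=\|\nabla^jL\|_{p_j}$. We obtain $f_j^2\le Cf_{j-1}f_{j+1}$ for $0<j<k$, and hence
\begin{equation}\label{e-int}
f_j\le Cf_0^{1-j/k}f_k^{j/k}\,.
\end{equation}
Consider a monomial of degree $r$ in $\mathcal P_k^\pm$, and set
$$\theta:=\textstyle\frac1k\sum_ij_i=\frac1k(2k+2-r)<2\,.$$
Since $\sum_i1/p_{j_i}=1$, H\"older's inequality and (\ref{e-int}) bound its integral by $Cf_0^{r-\theta}f_k^\theta$. We have $(r-\theta)/(1-\theta/2)=2k+2$. So for any $\gamma>0$, Young's inequality bounds this in turn by $\gamma f_k^2+C_\gamma f_0^{2k+2}$. As $c_k^\pm\ne0$, Lemma \ref{l-lead} with $\gamma$ small gives the assertion for $j=k$. The other cases follow from (\ref{e-int}).
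\end{proof}

\section{Convex hypersurfaces of finite total curvature}\label{s-liou}

\begin{proof}[Proof of Lemma \ref{l-liou}]
The hypersurface $\Sigma$ cannot be a cylinder, that is, a product with a straight line, since $\int|L|^{m-1}$ would then be zero or infinite. A complete flat hypersurface is a cylinder by the theorem of Hartman and Nirenberg \cite{HN}. So the sectional curvature of $\Sigma$ is non-negative and not identically zero. By Sacksteder's theorem \cite{Sa}, a complete hypersurface with this property is embedded and bounds a closed convex set $K$. This set contains no line, as $\Sigma$ is not a cylinder.

Suppose that $K$ is unbounded. Since $K$ contains no line, there is a unit vector $e$ such that $x\cdot e$ is proper and bounded below on $K$. We translate so that the minimum is attained at $0\in K$. For $h>0$ the slice
$$K_h:=K\cap\{x\cdot e=h\}$$
is a compact convex body in a hyperplane. Denote its relative boundary by $\Sigma_h$. Choose $R$ with $|x|\le R$ on $K_1$. For $h\ge1$, convexity gives $K_h\subset hK_1$. Thus
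\begin{equation}\label{e-slice}
|x|\le Rh\ \text{ on }K_h\quad\text{and}\quad\vol(\Sigma_h)\le h^{m-2}\vol(\Sigma_1)\,.
\end{equation}

We claim that the slices meet $\Sigma$ at angles which are bounded away from zero. Let $x\in\Sigma_h$ with $h\ge1$. Write the outward unit normal at $x$ as $\nu=\nu'+\alpha e$ with $\nu'\perp e$. Since $0\in K$ we have $\nu\cdot x\ge0$, and so $\alpha\ge-R|\nu'|$. The unbounded set $K$ contains a ray from $0$, with a direction $v$ satisfying $v\cdot e=1$ and $|v|\le R$. Since $\nu\cdot v\le0$, we also have $\alpha\le R|\nu'|$. Hence $|\nu'|\ge(1+R^2)^{-1/2}$, which proves the claim.

Let $L_h$ be the second fundamental form of $\Sigma_h$ in its hyperplane. The restriction of $L$ to $T\Sigma_h$ is $|\nu'|L_h$, so $|L|\ge c|L_h|$ with $c>0$ independent of $h$. The Gauss map of $\Sigma_h$ has degree one, so
$$\int_{\Sigma_h}|L_h|^{m-2}\ge\int_{\Sigma_h}\det L_h=\vol(S^{m-2})\,.$$
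H\"older's inequality and (\ref{e-slice}) then give $\int_{\Sigma_h}|L|^{m-1}\ge c'/h$ with $c'>0$. By the coarea formula,
$$\int_\Sigma|L|^{m-1}\ge c'\int_1^\infty\frac{dh}h=\infty\,.$$
This contradiction shows that $K$ is bounded.
\end{proof}

\section{The proofs of Theorems \ref{t-main}, \ref{t-neg} and \ref{t-ball}}\label{s-proof}

All three theorems follow from one criterion.

\begin{lemma}\label{l-crit}
Let $m\ge3$ and $p>m-1$. Let $\mathcal F$ be a family of domains in $\R^m$ with the same Dirichlet spectrum, or with the same Neumann spectrum. Suppose that
$$\int_{\partial M}|L|^{m-1}+\int_{\partial M}|L^-|^p\le E\quad\text{for all}\quad M\in\mathcal F\,.$$
Then $\sup_{\partial M}|\nabla^kL|$ is bounded on $\mathcal F$ for every $k\ge0$.
\end{lemma}

\begin{proof}
We begin with an observation. Consider a family of domains on which $\sup|L|$ and $\int|L|^{m-1}$ are bounded, and on which $a_{2k+3}^\pm$ is bounded for each sufficiently large $k$. Then
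\begin{equation}\label{e-obs}
\sup|\nabla^jL|\ \text{ is bounded on this family for every }j\,.
\end{equation}
Indeed, Lemma \ref{l-est} with $k$ large bounds each $\nabla^jL$ in $L^q$ for some $q>m-1$. The bound on $L$ shows that every boundary point has a neighborhood in $\partial M$ which is a graph, with slope at most $1$, over a ball of fixed radius. We apply Morrey's inequality on these graphs to the function $|\nabla^jL|$, whose gradient is at most $|\nabla^{j+1}L|$. This gives (\ref{e-obs}).

It therefore suffices to bound $\sup|L|$ on $\mathcal F$. Suppose that there are $M_i\in\mathcal F$ and $x_i\in\partial M_i$ with
$$\rho_i:=\max_{\partial M_i}|L|=|L|(x_i)\to\infty\,.$$
Let $\tilde M_i:=\rho_i(M_i-x_i)$. On $\partial\tilde M_i$ we have
\begin{equation}\label{e-scale}
|L|\le1=|L|(0),\quad\int|L|^{m-1}\le E,\quad\int|L^-|^p\le\rho_i^{m-1-p}E\to0\,.
\end{equation}
Moreover $a_n^\pm(\tilde M_i)=\rho_i^{m-n}a_n^\pm(M_i)$ is bounded for each $n\ge m$. So (\ref{e-obs}) applies to the domains $\tilde M_i$.

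Let $\Sigma_i$ be the component of $\partial\tilde M_i$ through $0$. By the Gauss equation and the graph property above, the $\Sigma_i$ have uniformly bounded geometry. By the Cheeger--Gromov and Arzel\`a--Ascoli theorems, a subsequence of the pointed hypersurfaces $(\Sigma_i,0)$ converges smoothly to a complete, connected, co-oriented immersed hypersurface $\Sigma$. By (\ref{e-scale}), the limit satisfies $L\ge0$ and $0<\int|L|^{m-1}\le E$. Lemma \ref{l-liou} shows that $\Sigma$ is compact. Hence the whole of $\Sigma_i$ converges smoothly to $\Sigma$, and $\Sigma_i$ lies in a fixed ball $\{|x|\le R\}$.

The interior of $\tilde M_i$ is connected, so it lies on one side of $\Sigma_i$. If it lay on the unbounded side, we would have $L\le-1/R$ at the point of $\Sigma_i$ farthest from $0$. This is impossible for large $i$, because $L\ge0$ on $\Sigma$. Thus $\tilde M_i\subset\{|x|\le R\}$. But $\vol(\tilde M_i)=\rho_i^m\vol(M_i)\to\infty$, since the volume is a spectral invariant. This is a contradiction.
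\end{proof}

For convex domains, curvature bounds imply compactness.

\begin{lemma}\label{l-conv}
Let $\mathcal F$ be the family of all convex domains in $\R^m$ with a given Dirichlet or Neumann spectrum. If $\sup|\nabla^kL|$ is bounded on $\mathcal F$ for every $k$, then $\mathcal F$ is compact.
\end{lemma}

\begin{proof}
By Blaschke's rolling theorem, every $M\in\mathcal F$ contains a ball of a fixed radius $r$. We translate its center to $0$. The domain contains the convex hull of this ball and any one of its points. As the volume is fixed, $M$ lies in a ball of a fixed radius $R$. We also have $\nu\cdot x\ge r$ on $\partial M$. Therefore $\partial M$ is the radial graph of a function with values in $[r,R]$ and uniformly bounded gradient. The bounds on $\nabla^kL$ bound this function in every $C^k(S^{m-1})$. Any sequence thus has a subsequence which converges in $C^\infty$. The limit is a smooth convex domain. It belongs to $\mathcal F$ since, by the min-max principle, each eigenvalue is continuous under $C^1$ convergence.
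\end{proof}

\begin{proof}[Proof of Theorem \ref{t-neg}]
Every term of $\mathcal C(L^+)$ is non-negative, and $L^+_{aa}\ge|L^+|$. Thus $\mathcal C(L^+)\ge\frac{40}3|L^+|^3$. We also have
$$|\mathcal C(L)-\mathcal C(L^+)|\le C|L^-||L|^2\quad\text{and}\quad|L|^3\le4|L^+|^3+4|L^-|^3\,.$$
Young's inequality now gives $|L|^3\le\mathcal C(L)+C|L^-|^3$. By Theorem \ref{t-known} (3),
$$\int_{\partial M}|L|^3\le360(4\pi)^2a_4^+(M)+C\vol(\partial M)^{1-3/p}\left(\int_{\partial M}|L^-|^p\right)^{3/p}.$$
The right side is bounded on $\mathcal F$. Apply Lemma \ref{l-crit} with $m=4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
A convex domain has $L^-=0$. Combine Theorem \ref{t-neg} with Lemma \ref{l-conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-ball}]
We normalize the common volume to be $\vol(B^m)$. Fix $k\ge1$, depending only on $m$, with $q:=2k+2\ge m-1$. By Lemmas \ref{l-crit} and \ref{l-conv}, it suffices to bound $I:=\int_{\partial M}|L|^q$ on the family.

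Let $0<\gamma<1$. Convex bodies of fixed volume and bounded surface area have bounded diameter. So by Blaschke's selection theorem and the equality case of the isoperimetric inequality, we may choose $\delta_m$ so small that each member of the family lies, after a translation, between the balls of radii $1-\gamma$ and $1+\gamma$ about $0$. Then $\nu\cdot x\ge1-\gamma$ and $|x|\le1+\gamma$ on $\partial M$. Hence $|\nu-x|^2\le5\gamma$.

We regard $\nu$ and $x$ as $\R^m$-valued functions on $\partial M$. They satisfy
$$|\nabla\nu|=|L|,\quad|\nabla^2\nu|\le|\nabla L|+|L|^2,\quad|\nabla x|^2=m-1\,.$$
An integration by parts gives
\begin{align*}
I&=\int|L|^{q-2}\langle\nabla\nu,\nabla(\nu-x)\rangle+\int|L|^{q-2}\langle\nabla\nu,\nabla x\rangle\\
&\le C\sqrt\gamma\int\{|L|^{q-2}|\nabla L|+|L|^q\}+C\int|L|^{q-1}\,.
\end{align*}
We use $|L|^{q-2}|\nabla L|\le|L|^q+|\nabla L|^{q/2}$, Lemma \ref{l-est} with $j=1$, and Young's inequality to obtain
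$$I\le C\sqrt\gamma\,\{I+|a_{2k+3}^\pm(M)|\}+\tfrac14I+C\vol(\partial M)\,.$$
The constant $C$ depends only on $m$. Choose $\gamma$ with $C\sqrt\gamma\le\frac14$. Then $I$ is bounded in terms of spectral invariants, as required.
\end{proof}

\end{document}
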